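\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\newcommand{\mcD}{\mathcal D}
\newcommand{\mcZ}{\mathcal Z}
\newcommand{\mcS}{\mathcal S}
\newcommand{\mcI}{\mathcal I}
\newcommand{\mcJ}{\mathcal J}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcB}{\mathcal B}
\newcommand{\mcR}{\mathcal R}
\newcommand{\grs}{\mathfrak s}
\newcommand{\gru}{\mathfrak u}
\newcommand{\grg}{\mathfrak g}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
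\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\begin{document}
\title[Common denominators on symmetric spaces]
{Common denominators for invariant distributions\\
on symmetric spaces and spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X=G/H$ be a reductive symmetric space over a non-Archimedean local
field. We prove that a single element of the Bernstein center of $G$,
generically nonzero on the spectrum of $X$, makes every $H$-invariant
distribution on $X$ with compact support modulo $H$ essentially compact.
It can be chosen in an explicit ideal, attached to the non-open orbits of
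parabolic subgroups. We also prove that these distributions form a coherent
sheaf on the Bernstein variety. When $X$ is a group, the first statement
is a conjecture of Braverman and Kazhdan.

For wavefront spherical varieties in characteristic zero we prove that all
orbital integrals have a common denominator and generate a coherent sheaf.
In this generality an arbitrary distribution with compact support modulo
$H$ need not have a denominator.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Basic notations}
Fix a non-Archimedean local field $F$, with valuation $v_F$, ring of
integers $\mathcal O$, uniformizer $\varpi$ and residue field
$\mathbb F_q$. We use the same letter for an algebraic group over $F$ and
for its group of $F$-points, and the corresponding gothic letter for its
Lie algebra. Cocharacters are defined over $F$ and written additively, and
$\varpi^\lambda=\lambda(\varpi)$. We put $\N=\{0,1,2,\ldots\}$.

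Let $G$ be a connected reductive group. Its Bernstein center
$\mcZ_G=\prod_\grs Z_\grs$ is the ring of regular functions on the variety
$\Omega_G$ of cuspidal supports; $e_\grs$ denotes the idempotent of the
component $\grs$. We write $\mcS(Y)$ for the locally constant compactly
supported complex functions on a space $Y$. If $G$ acts on $Y$, then
$C^\infty(Y)$ consists of the functions fixed by an open subgroup. The
coinvariants of a group $J$ in a representation $V$ are denoted by $V_J$.

\subsection{Invariant distributions and the relative Bernstein center}
Let $H\subset G$ be a smooth subgroup such that $X=G(F)/H(F)$ has an
invariant measure, and let $x_0\in X$ be the base point. Let $\mcD_X$ be
the space of $H$-invariant distributions on $X$. The formula
$$
 (T_\alpha f)(gx_0)=\alpha(g^{-1}f)
$$
identifies $\mcD_X$ with $\Hom_G(\mcS(X),C^\infty(X))$. The center $\mcZ_G$
acts by $(z\alpha)(f)=\alpha(zf)$, so that $T_{z\alpha}=zT_\alpha$.

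We compare two subspaces of $\mcD_X$. The first is the \emph{relative
Bernstein center}
$$
 \mcZ_X=\{\alpha\in\mcD_X:T_\alpha\mcS(X)\subset\mcS(X)\}=\End_G(\mcS(X)),
$$
whose elements are called \emph{essentially compact}. The second is the
space $\mcD_X^c$ of \emph{bounded} distributions: those supported in $HC$
for some compact $C\subset X$. The ideal of common denominators is
$$
 \mcJ_X=\{z\in\mcZ_G:z\,\mcD_X^c\subset\mcZ_X\}.
$$

In general a large ideal of $\mcZ_G$ acts on $\mcS(X)$ by zero, and its
elements are denominators for a trivial reason. To exclude them, let
$\Sigma_X\subset\Omega_G$ be the zero set of this ideal; we call it the
\emph{spectrum} of $X$. An element of $\mcZ_G$ is \emph{generic} if it does
not vanish identically on any irreducible component of $\Sigma_X$.

In the \emph{group case} one has $G=G_1\times G_1$, the subgroup $H$ is the
diagonal, and $X=G_1$. Here $\mcZ_G$ acts on $\mcS(X)$ through its quotient
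$\mcZ_X=\mcZ_{G_1}$, and the generic elements are those which map to
non-zero-divisors. Braverman and Kazhdan \cite[Conjecture 1.1]{BK}
conjectured that $\mcJ_X$ contains such an element. They proved this, and
computed the ideal, when $G_1$ is a product of general linear groups or
$\mathrm{SL}(2)$.

\subsection{The denominators for symmetric spaces}
We say that $X$ is a \emph{symmetric space} if $H$ is an open algebraic
subgroup of the fixed group $G^\theta$ of an involution $\theta$, and either
$\operatorname{char}F\ne2$ or we are in the group case.

A parabolic subgroup $P$ is \emph{$\theta$-split} if $\theta(P)$ is
opposite to it. We then write $P=MU$ with $M=P\cap\theta(P)$, and put
$H_P=(M\cap H)U$. Let $X_P^\circ$ be the union of the open $P$-orbits in
$X$. The space
$$
 Q_P=\mcS(X\smallsetminus X_P^\circ)_{H_P}
$$
is a quotient of the $\mcZ_G$-module $\mcS(X)_U$. Define
$$
 \mcI_X=\bigcap_{P\ \theta\text{-split}}\Ann_{\mcZ_G}(Q_P).
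$$

\begin{theorem}\label{T:main}
Let $X$ be a symmetric space.
\begin{enumerate}
\item One has $\mcI_X\subset\mcJ_X$.
\item The ideal $\mcI_X$ contains a generic element.
\item For every Bernstein component $\grs$, the space $e_\grs\mcD_X^c$ is
a finitely generated $Z_\grs$-module, and it contains $e_\grs\mcZ_X$.
\end{enumerate}
\end{theorem}

Thus the bounded distributions, which are defined by a geometric condition,
form a coherent sheaf on $\Omega_G$. This sheaf coincides with the relative
Bernstein center outside the zero set of $\mcI_X$, a nowhere dense subset
of the spectrum. In the group case, parts (1) and (2) give the following.

\begin{corollary}
Conjecture~1.1 of \cite{BK} holds for every connected reductive group over
every non-Archimedean local field.
\end{corollary}

\subsection{The denominators for spherical varieties}
Suppose that $\operatorname{char}F=0$ and that a minimal parabolic subgroup
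has an open orbit on $G/H$. One calls $X$ \emph{wavefront} if its cone of
invariant valuations is the image of the negative Weyl chamber; see
\cite{SV} and, for nonsplit groups, \cite{KK}. Besides symmetric spaces,
this class contains the Rankin--Selberg, triple product and
Gan--Gross--Prasad varieties. An \emph{orbital measure} is an invariant
measure on an $H$-orbit in $X$ which is finite on compact subsets of $X$.

\begin{theorem}\label{T:spherical}
Let $X$ be wavefront.
\begin{enumerate}
\item There is a generic $z\in\mcZ_G$ such that $z\alpha\in\mcZ_X$ for
every orbital measure $\alpha$.
\item For every $\grs$, the distributions $e_\grs\alpha$, where $\alpha$
runs over all orbital measures, generate a finitely generated
$Z_\grs$-module.
\end{enumerate}
\end{theorem}

This is deduced from Theorem~\ref{T:constructible}, which applies to any
family of smooth functions on $X$, of fixed level, given by semi-algebraic
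exponential integrals.

\subsection{Two examples}
The first example shows that the ideal $\mcI_X$ can be optimal. The second
shows that Theorem~\ref{T:spherical} does not extend to all bounded
distributions.

\begin{theorem}\label{T:examples}
\begin{enumerate}
\item Let $\operatorname{char}F\ne2$, and let $X=\SO(V)/\SO(x_0^\perp)$ be
the quadric $(x,x)=1$ in a quadratic space $V$ of dimension $n\geq3$.
Assume that $x_0^\perp$ is isotropic. Then $\mcJ_X=\mcI_X$, and this is the
maximal ideal of one point $\omega_n\in\Omega_G$. It is the cuspidal
support of the representation obtained by normalized induction of
$|\cdot|^{2-n/2}$ from the stabilizer of an isotropic line.
\item On $X=\PGL(2)^3/\PGL(2)$ there is a bounded invariant measure
$\alpha$ such that $z\alpha\notin\mcZ_X$ for every generic $z$.
\end{enumerate}
\end{theorem}

\begin{remark*}
We do not claim that $\mcJ_X=\mcI_X$ for all symmetric spaces, and we do
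not address the endoscopic description of the denominator ideal proposed in
\cite[Conjecture 1.5]{BK}.
\end{remark*}

\subsection{Sketch of the proof of Theorem~\ref{T:main}}
The argument of \cite{BK} depends on the classification of tempered
representations of $\mathrm{GL}(N)$ and on its Plancherel measure. We use
neither. Any sequence going to infinity in $X$ has a subsequence which does
so in the direction of a $\theta$-split parabolic subgroup $P$. In that
direction $T_\alpha f$ depends only on the class of $f$ in
$\mcS(X)_{H_P}$. If $f$ is supported in $X_P^\circ$, its translates leave
the support of a bounded $\alpha$. An element of $\mcI_X$ makes every $f$
equivalent to such a function, which gives (1). The stabilizer of a point
in a non-open orbit contains a torus which forces an equation on the
cuspidal support, and this gives (2). For (3), we read the same equation as
a recurrence expressing the value of $T_\alpha f$ at a distant point
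through its values at nearer points. With its help we show that a
distribution supported far away is a $Z_\grs$-linear combination of its own
shifts toward the origin.

Several ingredients come from earlier work. Moy and Tadi\'c \cite{MT}
constructed central distributions from combinations of orbital integrals.
A Bernstein center for spherical varieties was studied by Delorme, Harinck
and Sakellaridis \cite{DHS}. Lemmas~\ref{L:limit} and \ref{L:fg} are forms
of the wavefront argument of \cite{KT,Lagier,SV}. The equation attached to
a non-open orbit is the one used by Blanc and Delorme \cite{BlD} to
construct rational families of periods; see also \cite{Offen} and the recent
papers \cite{CC,CM}. Our descent along a distance function is modelled on
the proof by Barbasch and Moy \cite{BM} of Howe's finiteness conjecture,
first established by Clozel \cite{Clozel}; for tangent spaces of symmetric
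spaces see \cite{RR}. The stratification by Newton points is the analogue
of that of He \cite{He}. Theorem~\ref{T:constructible} rests on Denef's
method \cite{Denef}.

\subsection{Outline of the paper}
Sections~\ref{sec:supports} and \ref{sec:infinity} contain the material
common to both settings. Parts (1) and (2) of Theorem~\ref{T:main} are
proved in Section~\ref{sec:denominators}, and part (3) in
Section~\ref{sec:coherence}. Section~\ref{sec:spherical} treats spherical
varieties and does not depend on these two sections. The examples occupy
Section~\ref{sec:examples}.

\section{Supports in the Bernstein variety}\label{sec:supports}
We use the following results of Bernstein; see \cite{BD} or \cite{Renard}.
\begin{enumerate}
\item[(B1)] Finitely generated smooth representations are noetherian. If
$V=e_\grs V$ is finitely generated and $K$ is a compact open subgroup, then
$V^K$ is finite over $Z_\grs$. Given $\grs$, there is a $K$ such that every
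$e_\grs V$ is generated by its $K$-fixed vectors.
\item[(B2)] For a parabolic subgroup $P=MU$, the natural morphism
$\iota:\Omega_M\to\Omega_G$ is finite. The center $\mcZ_G$ acts on
normalized Jacquet modules, and on representations obtained by normalized
induction, through $\iota^*:\mcZ_G\to\mcZ_M$.
\end{enumerate}
We put $\delta_P(m)=|\det\Ad(m)|_\gru|$, so that the normalized Jacquet
module is $V_U\otimes\delta_P^{-1/2}$. Central elements of the group $M$
are regarded as elements of $\mcZ_M$.

The \emph{support} of a $\mcZ_G$-module $Q=\bigoplus e_\grs Q$ is the union
of the zero sets of the ideals $\Ann(e_\grs Q)\subset Z_\grs$. Thus
$\Sigma_X=\Supp\mcS(X)$. The support of an extension is the union of the
supports of its two terms. By finiteness of $\iota$, restricting scalars
from $\mcZ_M$ to $\mcZ_G$ replaces the support by its image.

A closed subset of a closed set $\Sigma$ is \emph{thin} in $\Sigma$ if it
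contains no irreducible component of $\Sigma$. A finite morphism preserves
strict inclusions of irreducible closed sets. Hence, if $E$ is thin in
$\Sigma\subset\Omega_M$ and $\iota(\Sigma)\subset\Sigma_X$, then $\iota(E)$
is thin in $\Sigma_X$. By prime avoidance on each component, a module whose
support is thin in $\Sigma_X$ is killed by a generic element. A finite
product of generic elements is generic.

\begin{lemma}\label{L:coinvariants}
Let $J\subset G$ be a closed subgroup and $V$ a smooth representation of
$G$. Then $\Supp V_J\subset\Supp\mcS(G/J)$.
\end{lemma}
\begin{proof}
Suppose that $z$ kills $\mcS(G/J)$. On $K$-fixed vectors $z$ acts by a
compactly supported measure. So for $\varphi\in C^\infty(G/J)^K$, the value
of $z\varphi$ at a given point depends only on the restriction of $\varphi$
to a compact $K$-stable set. Therefore $z$ kills $C^\infty(G/J)$. Every
functional on $V_J$ is the composition of a $G$-map $V\to C^\infty(G/J)$
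with evaluation at the base point, so $z$ kills $V_J$.
\end{proof}

\section{A general geometric construction}\label{sec:infinity}
\subsection{Setup}
We write $G_x$ for the stabilizer of $x\in X$.

\begin{definition}\label{D:sector}
A \emph{sector} consists of a point $x\in X$, opposite parabolic subgroups
$P_0=M_0U_0$ and $\bar P_0=M_0\bar U_0$, and cocharacters
$\lambda_1,\ldots,\lambda_r$ of the center of $M_0$, such that:
\begin{enumerate}
\item[(a)] the weights of each $\lambda_i$ on $\gru_0$ are nonnegative;
\item[(b)] $\bar{\mathfrak p}_0+\grg_x=\grg$ and
$\bar P_0\cap G_x\subset M_0$;
\item[(c)] the preimage of $G_x$ under
$(\lambda_1,\ldots,\lambda_r):\Gm^r\to G$ is finite.
\end{enumerate}
We identify $n\in\Z^r$ with $\sum n_i\lambda_i$. A \emph{polar
decomposition} is a finite set of sectors and a compact set
$\Gamma\subset G$ such that the sets $\Gamma\varpi^{-n}x$, $n\in\N^r$,
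cover $X$.
\end{definition}

\begin{proposition}\label{P:polar}
Symmetric spaces and wavefront varieties have polar decompositions. For a
symmetric space there is one with the following properties. In every sector
$x=x_0$, $\theta\lambda_i=-\lambda_i$ and $\bar P_0=\theta(P_0)$. Every
rational cocharacter $\nu$ with $\theta\nu=-\nu$ is $H$-conjugate to some
$\sum a_i\lambda_i$ with $a_i\geq0$.
\end{proposition}
\begin{proof}
In a symmetric space, the maximal split tori inverted by $\theta$ form
finitely many $H$-conjugacy classes, and $X$ is the union of the sets
$\Gamma Ax_0$, where $A$ runs over representatives and $\Gamma$ is compact
\cite[Theorem 1.1]{BO}. In the group case this is the Cartan decomposition.
Divide each $X_*(A)_{\mathbb R}$ into rational simplicial cones on which no
weight of $A$ in $\grg$ changes sign. Let $\lambda_1,\ldots,\lambda_r$ be
integral generators of such a cone, and let $P_0$ be defined by their sum.
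Then $\bar P_0=\theta(P_0)$. Condition (b) holds because
$\xi+\theta\xi\in\mathfrak h$ for $\xi\in\gru_0$ and
$\bar P_0\cap H\subset\bar P_0\cap P_0$. Condition (c) holds because
$A\cap H$ is killed by $2$. It remains to enlarge $\Gamma$.

For a spherical variety, the local structure theorem of \cite{KK} gives a
parabolic subgroup $\bar P_0=M_0\bar U_0$ and an $M_0$-orbit
$X_{\mathrm{el}}$ such that $\bar U_0\times X_{\mathrm{el}}\to G/H$ is an
open embedding. The isotropic simple factors of $M_0$ act trivially on
$X_{\mathrm{el}}$, and the split center $A_0$ of $M_0$ acts through a free
action of a quotient torus $A_X$. The weak polar decomposition
\cite[Section 13]{KK} says that $(G/H)(F)=\Gamma A_X^-E$. Here $\Gamma$ is
compact, $E\subset X_{\mathrm{el}}(F)$ is finite, and $A_X^-\subset A_X$ is
the part defined by the valuation cone. The orthogonal projection to
$X_*(A_0)_{\mathbb R}$ preserves the negative chamber. So in the wavefront
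case the valuation cone is the image of the cone of cocharacters of $A_0$
with nonpositive weights on $\gru_0$. Divide the valuation cone into
rational simplicial cones, lift multiples of their generators to
cocharacters $-\lambda_i$ of this kind, let $x$ run over $E\cap X$, and
enlarge $\Gamma$.
\end{proof}

From now on such a polar decomposition is fixed.

\subsection{The limit subgroups}
A \emph{face} is a sector together with a nonempty set
$I\subset\{1,\ldots,r\}$. Let $P=MU$ be the parabolic subgroup defined by
$\sum_{i\in I}\lambda_i$, so that this cocharacter has positive weights on
$\gru$, and let $\bar P=M\bar U$ be its opposite. The $\lambda_i$, $i\in I$,
are central in $M$. By (b), the orbit $\bar Px$ is open and
$\bar P\cap G_x$ projects injectively to $M$. Denote its image by $M_x$; it
is a closed subgroup, and $\bar Px\to M/M_x$ is a principal $\bar U$-bundle.
Put
$$
 H_P=M_xU,\qquad \Sigma_P=\Supp\mcS(M/M_x)\subset\Omega_M.
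$$
For a symmetric space, $P$ is $\theta$-split and $M_x=M\cap H$, in
agreement with the introduction.

Once a face is given, the letter $b$ denotes an element $\varpi^n$ with
$n\in\N^I$. A statement holds \emph{for deep $b$} if it holds as soon as
all coordinates of $n$ are large enough. We write $b_j\to\infty$ if all the
coordinates tend to infinity.

\begin{lemma}\label{L:limit}
Let $K\subset G$ be a compact open subgroup.
\begin{enumerate}
\item A sequence in $X$ which leaves every compact set has a subsequence
$y_j\in Kgb_j^{-1}x$, for a fixed face, a fixed
$g\in\Gamma\varpi^{-\N^r}$, and $b_j\to\infty$.
\item Fix a face and $h\in H_P$. Then $(bh)^{-1}x\in Kb^{-1}x$ for deep $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), note that $\Gamma$ meets finitely many cosets $K\gamma$, and that a
sequence in $\N^r$ has a subsequence in which each coordinate is constant or
tends to infinity.

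For (2), write $h^{-1}=um$ with $u\in U$ and $m\in M_x$. Then $mx=\bar ux$
for some $\bar u\in\bar U$. Since $bub^{-1}\to1$ and the orbit map
$\bar P\to X$ is a submersion, we have $bub^{-1}x=\bar p_bx$ with
$\bar p_b\in\bar P$ tending to $1$. Hence
$$
 (bh)^{-1}x=u(b^{-1}\bar ub)u^{-1}\cdot(b^{-1}\bar p_bb)\cdot b^{-1}x.
$$
Conjugation by $b^{-1}$ contracts $\bar U$ and fixes $M$, so the first two
factors tend to $1$.
\end{proof}

We shall use (2) in two forms. First, let $V\subset C^\infty(X)$ be a
subrepresentation. If $\varphi\in V$ has image zero in $V_{H_P}$, then
$\varphi(b^{-1}x)=0$ for deep $b$. Second, suppose that $x=x_0$ and that
$f,f'\in\mcS(X)$ have the same image in $\mcS(X)_{H_P}$. Then
\begin{equation}\label{E:limit}
 \alpha(bf)=\alpha(bf')\qquad\text{for deep $b$ and all }\alpha\in\mcD_X,
\end{equation}
and the required depth does not depend on $\alpha$. Indeed, write
$f-f'=\sum(h_i-1)f_i$, take $K$ fixing all the $f_i$, and use
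$\alpha(bh_if_i)=(T_\alpha f_i)((bh_i)^{-1}x_0)$.

\begin{lemma}\label{L:thin}
Let $V$ be a smooth representation of $G$, and let $Q$ be a quotient of the
$\mcZ_M$-module $V_{H_P}$. Then $\Supp Q\subset\Sigma_P$. If $\Supp Q$ is
thin in $\Sigma_P$, then $Q$ is killed by a generic element of $\mcZ_G$.
\end{lemma}
\begin{proof}
The inclusion is Lemma~\ref{L:coinvariants} for the representation $V_U$ of
$M$. The center $\mcZ_G$ acts on $V_U$ through the finite morphism
$\iota'(\omega)=\iota(\omega\otimes\delta_P^{-1/2})$, so it suffices to show
that $\iota'(\Sigma_P)\subset\Sigma_X$. Integration over $\bar U$ identifies
$\mcS(\bar Px)_{\bar U}$ with $\mcS(M/M_x)\otimes\delta_P^{-1}$. Since
$\bar Px$ is open, the normalized Jacquet module of $\mcS(X)$ with respect
to $\bar P$ contains $\mcS(M/M_x)\otimes\delta_P^{-1/2}$. Now apply (B2).
\end{proof}

\subsection{Finite generation of the test functions}
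Let $e_K$ denote averaging over $K$.

\begin{lemma}\label{L:fg}
Fix a sector and a compact open subgroup $K$. For a sufficiently small
compact open subgroup $K'$, the function $f_x=\vol(K'x)^{-1}\one_{K'x}$
satisfies
\begin{equation}\label{E:generators}
 \one_{K\varpi^{-n}x}=\vol(K\varpi^{-n}x)\,e_K\varpi^{-n}f_x,\qquad n\in\N^r.
\end{equation}
Consequently each $e_\grs\mcS(X)$ is a finitely generated representation.
\end{lemma}
\begin{proof}
By (a), there is a neighbourhood $W$ of $1$ in $\bar P_0$ such that
$\varpi^{-n}W\varpi^n\subset K$ for all $n\in\N^r$. By (b) we can arrange
that $K'x\subset Wx$. Then $\varpi^{-n}f_x$ has integral $1$ and is
supported in the single orbit $K\varpi^{-n}x$, which gives
\eqref{E:generators}.

The translate of a sector by an element of $G$ is a sector. Hence there are
finitely many sectors for which the sets $K\varpi^{-n}x$ cover $X$. So
$\mcS(X)^K$ lies in the subrepresentation generated by finitely many
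functions $f_x$. Take $K$ as in the last assertion of (B1).
\end{proof}

\section{Proof of the theorem for symmetric spaces: denominators}
\label{sec:denominators}
\subsection{Some notation}
In this section and the next, $X$ is a symmetric space. Define
$s:X\to G$ by $s(gx_0)=g\theta(g)^{-1}$. This map is proper, since
$G/H\to G$ is a finite morphism, and $s(gx)=gs(x)\theta(g)^{-1}$. The
stabilizer $G_x$ is open in the fixed group of the involution
$\theta_x=\Ad(s(x))\circ\theta$.

Recall that to $g\in G$ one attaches a rational cocharacter $\nu(g)$, its
\emph{Newton point} \cite{Deligne}. In every algebraic representation, the
weight space of $\nu(g)$ of weight $a$ is the sum of the generalized
eigenspaces of $g$ for the eigenvalues of valuation $a$. The element $g$
centralizes $\nu(g)$, and $\nu(g)$ takes values in every Levi subgroup
containing $g$. Its denominator is bounded in terms of $G$. Its conjugacy
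class is locally constant in $g$, because Newton polygons are. Put
$\nu_x=\nu(s(x))$. Then $\theta\nu_x=-\nu_x$, and $\nu_{hx}=h\nu_xh^{-1}$
for $h\in H$.

Choose a faithful representation of $G$ which is isomorphic to its
composition with $\theta$. Its trace form gives an inner product
$\langle\ ,\ \rangle$ on the cocharacters of each split torus, invariant
under conjugation and under $\theta$. It also gives a metric $d$ on the
extended Bruhat--Tits building $\mcB$, on which $\theta$ acts by an
isometric involution \cite[Section 4.2]{BO}. Put
$$
 B_R=\{x\in X:|\nu_x|\leq R\}.
$$
These sets are $H$-stable, open and closed, and they exhaust $X$.

\begin{lemma}\label{L:bounded}
An invariant distribution is bounded if and only if it is supported in some
$B_R$.
\end{lemma}
\begin{proof}
We have to show that $B_R\subset HC$ for a compact $C$. Let $x\in B_R$ and
$g=s(x)$. On the building of the centralizer of $\nu_x$, the element $g$ is
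the product of a central translation of length $|\nu_x|$ and an isometry
with bounded orbits. The latter has a fixed point. So the convex set
$\{p\in\mcB:d(p,gp)\leq R\}$ is nonempty. It is $\theta$-stable because
$\theta(g)=g^{-1}$, and taking a midpoint we find in it a point $p$ fixed by
$\theta$. Write $p=g_1p_0$ with $p_0$ in a fixed compact set. Then
$s(g_1^{-1}x_0)=g_1^{-1}\theta(g_1)$ sends $\theta p_0$ to $p_0$, so it lies
in a fixed compact set. Since $s$ is proper, after moving $x$ and $p$ by an
element of $H$ we may assume that $p$ lies in a fixed compact set. The same
is then true of $s(x)$, and hence of $x$.
\end{proof}

\subsection{The open orbits}
Let $P=MU$ be $\theta$-split and $\bar P=\theta(P)$. The subgroup
$\theta_x(P)$ is opposite to $P$ exactly when $s(x)\in UM\bar U$. Such
points have open $P$-orbits, and the remaining points lie in a proper
subvariety. Thus $X_P^\circ=s^{-1}(UM\bar U)$. If $s(x)=um\bar u$, the
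relation $\theta(s(x))=s(x)^{-1}$ gives $\bar u=\theta(u)^{-1}$, so that
$s(u^{-1}x)=m$. Therefore the action map is an isomorphism of analytic
manifolds
$$
 U\times X_M\simeq X_P^\circ,\qquad X_M=s^{-1}(M).
$$

Suppose now that $P$ comes from a face. The map $H/(M\cap H)\to G/\bar P$ is
an open embedding. Choose an analytic map $u\mapsto h(u)\in H$, defined near
$1\in U$, with $h(1)=1$ and $h(u)\in u\bar P$.

\begin{lemma}\label{L:chart}
Let $U_1\subset U$ and $C\subset X_M$ be compact and open, and let
$f\in\mcS(U_1C)$. For deep $b$ the map
$$
 bU_1b^{-1}\times bC\longrightarrow X,\qquad (u,y)\longmapsto h(u)y,
$$
is a homeomorphism onto $bU_1C$, and $(bf)(h(u)y)=(bf)(uy)$ on its domain.
\end{lemma}
\begin{proof}
Write $h(u)=u\,\bar p(u)$. After translation by $b^{-1}$ our map becomes
$$
 U_1\times C\longrightarrow X,\qquad
 (u,y)\longmapsto u\cdot b^{-1}\bar p(bub^{-1})b\cdot y.
$$
Replace $b$ by the image of a variable point $t\in(F^\times)^I$. Conjugation
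by $t$ on $U$ and by $t^{-1}$ on $\bar P$ extend regularly to $t\in F^I$, and
at $t=0$ the first is the constant map to $1$. We obtain an analytic family
of maps $\Psi_t$, defined for $t$ near $0$, with $\Psi_0(u,y)=uy$. By the
inverse function theorem and compactness, for small $t$ the map $\Psi_t$ is
an isomorphism onto $U_1C$ and $f\circ\Psi_t=f\circ\Psi_0$.
\end{proof}

\begin{corollary}\label{C:escape}
Let $f\in\mcS(X_P^\circ)$.
\begin{enumerate}
\item Given $R$, the function $bf$ vanishes on $B_R$ for deep $b$.
\item The function $f$ is a finite sum of functions
$f_l\in\mcS(X_P^\circ)$ such that, for deep $b$, the function
$x\mapsto|\nu_x|$ is constant on the support of each $bf_l$.
\end{enumerate}
\end{corollary}
\begin{proof}
By the lemma $bU_1C\subset HbC$. For $y\in C$ and $b=\varpi^n$ we have
$s(by)=b^2s(y)$, hence
\begin{equation}\label{E:newton}
 \nu_{by}=2n+\nu_y.
\end{equation}
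The $\nu_y$, $y\in C$, fall into finitely many $M$-conjugacy classes. This
proves (1). For (2), partition $C$ according to the class.
\end{proof}

\subsection{The other orbits}
Let $P=MU$ be $\theta$-split. It has finitely many orbits on $X$, and for
every $y$ it contains a $\theta_y$-stable maximal split torus
\cite[Lemma 2.4 and Corollary 6.16]{HW}. In the group case both facts follow
from the Bruhat decomposition. Given an orbit $O$, we can therefore choose
$y\in O$ so that $\sigma=\theta_y$ preserves a maximal split torus
$A\subset M$. The orbit is open exactly when $\sigma(\gru)=\bar\gru$. Put
$$
 L=M\cap\sigma(M),\qquad N=M\cap\sigma(U),
$$
so that $LN$ is a parabolic subgroup of $M$.

\begin{lemma}\label{L:resonance}
Let $\lambda$ be a cocharacter of the center of $M$, and put
$\mu=\lambda+\sigma\lambda$. There is a constant $c\ne0$ such that
$\mcS(O)_U$ is killed by every element of $\mcZ_M$ whose image in $\mcZ_L$
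is divisible by $\varpi^\mu-c$.
\end{lemma}
\begin{proof}
Put $P_y=P\cap G_y$. The cocharacter $\mu$ is central in $L$ and takes
values in $P_y$. We first show that every $n\in N$ is the image in $M$ of an
element of $P_y$.

Put $p=n\sigma(n)$ and $w=p^{-1}\sigma(p)$. The element $w$ is a commutator
of $n\in M\cap\sigma(U)$ and $\sigma(n)\in\sigma(M)\cap U$. Hence
$w\in U\cap\sigma(U)$, and $\sigma(w)=w^{-1}$. There is
$w_1\in U\cap\sigma(U)$ with $w=w_1\sigma(w_1)^{-1}$. If
$\operatorname{char}F\ne2$, take the unique square root of $w$ in this
unipotent group. In the group case, take the component of $w$ in the first
factor. Then $pw_1$ is fixed by $\sigma$ and has image $n$ in $M$. Let
$\lambda_0$ be a central cocharacter of $M$ defining $P$. The element
$\varpi^{\lambda_0+\sigma\lambda_0}$ of $P_y$ contracts $n$, $\sigma(n)$ and
$w_1$ to $1$. Since $G_y$ is open in $G^\sigma$, it follows that
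$pw_1\in P_y$. It also follows that every continuous character of $P_y$ is
trivial on $pw_1$.

Integration over $P_y$ is a surjection $\mcS(P)\to\mcS(O)$. On
$U$-coinvariants it gives an $M$-equivariant surjection
$\mcS(M)\to\mcS(O)_U$. Right translation by the image of an element of $P_y$
multiplies this map by a positive character of $P_y$. So the map factors
through $\mcS(M/N)$, which is parabolically induced from $\mcS(L)$. Right
translation by $\varpi^\mu$ on $\mcS(M/N)$ is induced by a nonzero multiple
of the action of $\varpi^{-\mu}$ on $\mcS(L)$. Therefore $\mcS(O)_U$ is a
quotient of a representation induced from a representation of $L$ on which
$\varpi^\mu$ is a scalar $c$. Apply (B2) to $L\subset M$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}(1)}
Let $z\in\mcI_X$, $\alpha\in\mcD_X^c$ and $f\in\mcS(X)$. Suppose that
$T_\alpha(zf)$ does not have compact support. By Lemma~\ref{L:limit}(1)
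there are a face, an element $g$ and a sequence $b_j\to\infty$ with
$\alpha(b_j\,zg^{-1}f)\ne0$. Since $z$ kills $Q_P$, the function $zg^{-1}f$
has the same image in $\mcS(X)_{H_P}$ as some $f^\circ\in\mcS(X_P^\circ)$.
By \eqref{E:limit}, $\alpha(b_jf^\circ)\ne0$ for large $j$. This contradicts
Corollary~\ref{C:escape}(1). \qed

\subsection{Proof of Theorem~\ref{T:main}(2)}
There are finitely many $H$-conjugacy classes of parabolic subgroups, and
$Q_G=0$. So it is enough to kill $Q_P$ for one proper $\theta$-split $P$.
Choose a central cocharacter $\lambda$ of $M$ which defines $P$ and
satisfies $\theta\lambda=-\lambda$. It gives a sector with $r=1$, to which
Lemma~\ref{L:thin} applies. We must show that the support of the
$\mcZ_M$-module $Q_P$ is thin in $\Sigma_P$.

The space $\mcS(X\smallsetminus X_P^\circ)$ has a finite filtration with
quotients $\mcS(O)$, where $O$ runs over the non-open orbits. By
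Lemma~\ref{L:resonance}, the support of $Q_P$ is contained in the union of
the sets
$$
 E_O=\text{the image in $\Omega_M$ of }
 \{\omega'\in\Omega_L:\omega'(\varpi^\mu)=c\},\qquad
 \mu=\lambda+\sigma\lambda.
$$
Let $a$ and $a'$ be the sums of the weights of $\lambda$ on $\gru$ and on
$\sigma(\gru)$. Then $\delta_P(\varpi^\mu)=q^{-a-a'}$. Among the
$\lambda$-stable subspaces of $\grg$ of dimension $\dim\gru$, the smallest
sum of weights is $-a$, and it is attained only on $\bar\gru$. Since $O$ is
not open, we get $a+a'>0$, that is, $\delta_P(\varpi^\mu)\ne1$.

A point $\omega\in\Omega_M$ has finitely many preimages $\omega'$ in
$\Omega_L$. If $\omega\otimes\delta_P^t\in E_O$, then
$\omega'(\varpi^\mu)\delta_P(\varpi^\mu)^t=c$ for one of them. This happens
for only countably many $t\in\C$.

On the other hand $\delta_P\circ\theta=\delta_P^{-1}$, so $\delta_P$ is
trivial on $M\cap H$. Hence $\Sigma_P$ is stable under the connected group
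of twists by $\delta_P^t$, and so is each of its irreducible components.
Therefore no component is contained in $\bigcup_OE_O$. \qed

\section{Proof of the theorem for symmetric spaces: finite generation}
\label{sec:coherence}
\subsection{A recurrence}
Fix a face. Let $\mathfrak a_M$ be the real span of the central cocharacters
of $M$, and define $v:M\to\mathfrak a_M$ by $\chi(v(m))=v_F(\chi(m))$ for
the algebraic characters $\chi$ of $M$. For $n\in\Z^I$ and a cocharacter
$\mu$ of $M$ one has $\langle n,v(\varpi^\mu)\rangle=\langle n,\mu\rangle$.

\begin{lemma}\label{L:recurrence}
Let $f\in\mcS(X)$ and $b_j=\varpi^{n_j}\to\infty$. After passing to a
subsequence, one can find $f^\circ\in\mcS(X_P^\circ)$ and finitely many
$c_l\in\C$, $m_l\in M$ such that
$$
 f=f^\circ+\sum_lc_l\,m_lf\quad\text{in }\mcS(X)_U,
 \qquad \langle n_j,v(m_l)\rangle\to-\infty\quad\text{for every }l.
$$
\end{lemma}
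\begin{proof}
Let $O$ be a non-open orbit, with $\sigma$ and $L$ as above. The sequence
$n_j+\sigma n_j$ is unbounded. Otherwise the weights of $\sigma n_j$ on
$\gru$ would be negative for large $j$, which would give
$\sigma(\gru)=\bar\gru$. This sequence lies in the span of the vectors
$\lambda_i+\sigma\lambda_i$, $i\in I$, and
$$
 2\langle n_j,\lambda_i+\sigma\lambda_i\rangle
 =\langle n_j+\sigma n_j,\lambda_i+\sigma\lambda_i\rangle.
$$
So along a subsequence $\langle n_j,\mu\rangle\to-\infty$ for some
$\mu=\pm(\lambda_i+\sigma\lambda_i)$.

Let $e\in\mcZ_M$ be a finite sum of Bernstein idempotents which fixes the
image of $f$ in $\mcS(X)_U$. Twisting by unramified characters of $M$ grades
$e\mcZ_M$ and $e\mcZ_L$ compatibly by the lattice $v(M)$. An element of
$e\mcZ_M$ of degree $a$ is a distribution supported on $v^{-1}(a)$. It
therefore sends a smooth vector to a finite combination of its translates by
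elements of $v^{-1}(a)$. The element $e\varpi^\mu\in e\mcZ_L$ has degree
$v(\varpi^\mu)$, and by (B2) it is integral over $e\mcZ_M$. Taking a
homogeneous part of an integral equation, we get
$$
 e\varpi^{d\mu}+\zeta_1\varpi^{(d-1)\mu}+\cdots+\zeta_d=0,\qquad
 \zeta_k\in e\mcZ_M,\quad\deg\zeta_k=k\,v(\varpi^\mu).
$$
With $c$ as in Lemma~\ref{L:resonance}, the image of
$D_O=e+\sum_kc^{-k}\zeta_k$ in $\mcZ_L$ is divisible by $\varpi^\mu-c$. Thus
$D_O$ kills $\mcS(O)_U$. Do this for each non-open orbit in turn. The product
of the $D_O$ kills $\mcS(X\smallsetminus X_P^\circ)_U$, so it sends $f$ into
$\mcS(X_P^\circ)_U$. Expanding the product gives the lemma.
\end{proof}

Fix $o\in\mcB$ and put $\|x\|=d(o,s(x)o)$. This function on $X$ is proper and
is fixed by an open subgroup of $G$.

\begin{lemma}\label{L:distance}
Fix $g\in G$ and $m\in M$. For deep $b=\varpi^n$,
$$
 \|g(bm)^{-1}x_0\|^2=\|gb^{-1}x_0\|^2+8\langle n,v(m)\rangle+O(1).
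$$
\end{lemma}
\begin{proof}
Let $\mcB_M\subset\mcB$ be the building of $M$. Write $g^{-1}o=uo_1$ and
$\theta(g)^{-1}o=\bar uo_2$ with $u\in U$, $\bar u\in\bar U$ and
$o_1,o_2\in\mcB_M$. Put $m_b=m^{-1}b^{-2}\theta(m)$. Then
$$
 \|g(bm)^{-1}x_0\|=d(uo_1,m_b\bar uo_2).
$$
For deep $b$ the element $m_b\bar um_b^{-1}$ fixes $uo_1$, and $m_b^{-1}um_b$
fixes $o_2$. So this distance equals $d(b^2mo_1,\theta(m)o_2)$. The building
$\mcB_M$ is the orthogonal product of a factor on which $b$ acts trivially
and of $\mathfrak a_M$, on which we let $M$ act by translation through $v$.
Hence the square of the distance is
$$
 |2n+v(m)-\theta v(m)+w|^2+O(1),
$$
where $w\in\mathfrak a_M$ depends only on $g$. Subtract the same expression
for $m=1$ and use $\theta n=-n$.
\end{proof}

\subsection{Detection on the open orbits}
Fix a component $\grs$. Each of the remaining steps is an application of the
next proposition.

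\begin{proposition}\label{P:detect}
Let $\alpha_j\in\mcD_X$ be a sequence with $e_\grs\alpha_j\ne0$, such that
each test function is killed by all but finitely many $\alpha_j$. After
passing to a subsequence, there are a face, a sequence $b_j\to\infty$ and a
function $f^\circ\in\mcS(X_P^\circ)$ with $\alpha_j(b_jf^\circ)\ne0$ for
all $j$.
\end{proposition}
\begin{proof}
By Lemma~\ref{L:fg} we may assume that $\varphi_j=T_{\alpha_j}f$ is nonzero
for a fixed $f\in e_\grs\mcS(X)$. Choose $K$ fixing both $f$ and
$\|\cdot\|$. Let $y_j$ be a point of the support of $\varphi_j$ with
$\|y_j\|$ minimal. On any given $K$-orbit, $\varphi_j$ vanishes for large
$j$. So $y_j$ leaves every compact set, and by Lemma~\ref{L:limit}(1) we may
assume that $y_j=gb_j^{-1}x_0$ with $b_j\to\infty$. Apply
Lemma~\ref{L:recurrence} to $g^{-1}f$. By \eqref{E:limit}, for large $j$,
$$
 \varphi_j(y_j)=\alpha_j(b_jf^\circ)
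   +\sum_lc_l\,\varphi_j\bigl(g(b_jm_l)^{-1}x_0\bigr).
$$
By Lemma~\ref{L:distance}, the points in the sum eventually have smaller norm
than $y_j$. Hence the sum vanishes.
\end{proof}

In the group case, the following consequence is a form of Howe's finiteness
theorem.

\begin{lemma}\label{L:finite}
For each $R$, the distributions $e_\grs\alpha$, with $\alpha\in\mcD_X$
supported in $B_R$, form a finite-dimensional space.
\end{lemma}
\begin{proof}
Otherwise there are $\alpha_j$ supported in $B_R$, with $e_\grs\alpha_j\ne0$,
which kill the first $j$ elements of a countable basis of $\mcS(X)$. Then
Proposition~\ref{P:detect} contradicts Corollary~\ref{C:escape}(1).
\end{proof}

\begin{lemma}\label{L:module}
The space $e_\grs\mcD_X^c$ is a $Z_\grs$-module containing $e_\grs\mcZ_X$.
\end{lemma}
\begin{proof}
Let $\mcD'$ consist of those $\alpha\in\mcD_X$ such that, for every face and
every $f^\circ\in\mcS(X_P^\circ)$, one has $\alpha(bf^\circ)=0$ for deep $b$.
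It contains $\mcD_X^c$ by Corollary~\ref{C:escape}(1). It contains $\mcZ_X$
because $b^{-1}x_0$ leaves every compact set. By (B2), $\mcS(X_P^\circ)_U$ is
a $\mcZ_G$-submodule of $\mcS(X)_U$, so $\mcD'$ is a $\mcZ_G$-module by
\eqref{E:limit}. It remains to prove that
$e_\grs\mcD'\subset e_\grs\mcD_X^c$.

Let $\alpha\in\mcD'$, and put $\alpha_j=(1-\one_{B_j})\alpha$. If all the
$e_\grs\alpha_j$ were nonzero, Proposition~\ref{P:detect} would give
$\alpha_j(b_jf^\circ)\ne0$ along a subsequence. Decompose $f^\circ=\sum f_l$
as in Corollary~\ref{C:escape}(2). For large $j$ the number
$\alpha_j(b_jf_l)$ is either $0$ or $\alpha(b_jf_l)$, and the latter also
vanishes. This contradiction shows that
$e_\grs\alpha=e_\grs(\one_{B_j}\alpha)$ for some $j$. Now use
Lemma~\ref{L:bounded}.
\end{proof}

\subsection{Restriction to a Levi subgroup}
Let $P=MU$ be $\theta$-split. Let $X_M'\subset X_M$ be the open set of points
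$y$ for which $1-\Ad s(y)$ is invertible on $\gru\oplus\bar\gru$. The action
map
\begin{equation}\label{E:etale}
 H\times^{M\cap H}X_M'\longrightarrow X
\end{equation}
is a local isomorphism. Indeed, both sides have dimension
$\dim U+\dim X_M$. For $\xi\in\gru\oplus\bar\gru$, the space
$\mathfrak h+\grg_y$ contains
$(\xi+\theta\xi)-(\xi+\theta_y\xi)=(1-\Ad s(y))\theta\xi$. Thus
$\mathfrak h+\mathfrak m+\grg_y=\grg$, and the map is a submersion.

The pullback of $\beta\in\mcD_X$ under \eqref{E:etale} is $H$-invariant. It
is therefore the integral over $H/(M\cap H)$ of the translates of a unique
$(M\cap H)$-invariant distribution $\beta^M$ on $X_M'$. Suppose that $P$
comes from a face. Normalize the invariant measure on $H/(M\cap H)$ so that,
near the base point, it corresponds to a fixed Haar measure $du$ under
$u\mapsto h(u)$. For $f\in\mcS(X_P^\circ)$ and $y\in X_M$ put
$(\mcR f)(y)=\int_Uf(uy)\,du$. By \eqref{E:newton}, a compact subset of $X_M$
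is moved into $X_M'$ by deep $b$. So Lemma~\ref{L:chart} gives
\begin{equation}\label{E:descent}
 \beta(bf)=\beta^M(\mcR(bf))
 \qquad\text{for deep $b$ and all }\beta\in\mcD_X,
\end{equation}
with a depth depending only on $f$. The map $\mcR$ factors through
$\mcS(X_P^\circ)_U$, and $\mcR(mf)=\delta_P(m)\,m\mcR f$ for $m\in M$.

\subsection{Shifting the Newton point}
For a rational cocharacter $\nu$ with $\theta\nu=-\nu$, put
$$
 Y_\nu=\{x\in X:\nu_x=\nu\},\qquad X_\nu=HY_\nu,
$$
and let $M_\nu$ be the centralizer of $\nu$. The set $Y_\nu$ is open in
$X'_{M_\nu}$, and \eqref{E:etale} restricts to a bijection
$H\times^{M_\nu\cap H}Y_\nu\to X_\nu$. So this bijection is a homeomorphism,
and the sets $X_\nu$ partition $X$ into open and closed subsets. By
Proposition~\ref{P:polar}, it is enough to consider
\begin{equation}\label{E:strata}
 \nu=\sum a_i\lambda_i,\qquad a_i\geq0,
\end{equation}
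in one of our sectors. If $X_\nu$ is nonempty, the denominators of the $a_i$
are bounded.

Fix a sector and an index $i$, and put $\lambda=\lambda_i$. Let $k\in\N$ and
$a_i>2k$. Then $\nu$ and $\nu-2k\lambda$ have the same centralizer, and
$\lambda$ is central in it. As in \eqref{E:newton}, the element
$\varpi^{-k\lambda}$ maps $Y_\nu$ onto $Y_{\nu-2k\lambda}$. This extends to
an $H$-equivariant homeomorphism
$$
 \tau_k:X_\nu\longrightarrow X_{\nu-2k\lambda}.
$$

Let $P_\lambda=M_\lambda U_\lambda$ be the parabolic subgroup defined by
$\lambda$, and put $\kappa=\delta_{P_\lambda}(\varpi^\lambda)$. By (B2), the
element $e_\grs\varpi^{-\lambda}$ is integral over $Z_\grs$. So there are
$z_0=e_\grs$ and $z_1,\ldots,z_d\in Z_\grs$ such that
\begin{equation}\label{E:integral}
 \sum_{k=0}^dz_k\varpi^{k\lambda}=0\quad\text{on }\mcS(X)_{U_\lambda}.
\end{equation}
The same relation holds for every conjugate of $\lambda$.

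\begin{proposition}\label{P:shift}
There is a constant $R>2d$ with the following property. If $\nu$ is as in
\eqref{E:strata} with $a_i\geq R$, and $\beta\in\mcD_X$ is supported on
$X_\nu$, then
$$
 \sum_{k=0}^d\kappa^kz_k\,\tau_{k*}\beta=0.
$$
\end{proposition}
\begin{proof}
Otherwise there are $\nu_j$, whose $i$th coordinates tend to infinity, and
$\beta_j$ supported on $X_{\nu_j}$, for which the corresponding sums
$\alpha_j=e_\grs\alpha_j$ are nonzero. The sets $X_{\nu_j-2k\lambda}$ leave
every compact set, so Proposition~\ref{P:detect} applies. It gives a face,
possibly of another sector, with parabolic subgroup $P=MU$, together with
$b_j$ and $f^\circ$. Choose $f_k\in\mcS(X_P^\circ)$ with the same image in
$\mcS(X)_U$ as $z_kf^\circ$. Choose $U_1$ and $C$ as in
Lemma~\ref{L:chart}, so that all the $f_k$ are supported in $U_1C$. By
\eqref{E:limit} and \eqref{E:descent}, for large $j$,
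\begin{equation}\label{E:nonzero}
 0\ne\alpha_j(b_jf^\circ)
  =\sum_k\kappa^k(\tau_{k*}\beta_j)^M\bigl(\mcR(b_jf_k)\bigr).
\end{equation}

We next describe $\tau_k$ on the relevant part of $X_M$. For
$y\in X_{\nu_j-2k\lambda}$, write $\nu_y=h(\nu_j-2k\lambda)h^{-1}$ with
$h\in H$, and put $\lambda_y=h\lambda h^{-1}$. Suppose that $y\in b_jC'$, for
a fixed compact set $C'\subset X_M$. By \eqref{E:newton}, the weights of
$\nu_y$ are bounded on $\mathfrak m$, tend to $+\infty$ on $\gru$ and tend to
$-\infty$ on $\bar\gru$. So for large $j$ these three spaces are sums of
weight spaces of $\nu_y$, and $\lambda_y$ takes values in $M$. By
Definition~\ref{D:sector}(a), the weights of $\nu_y$ tend to $+\infty$ where
$\lambda_y$ is positive, and to $-\infty$ where it is negative. Hence, for
large $j$, the cocharacter $\lambda_y$ is central in $M$ and has nonnegative
weights on $\gru$.

Such a cocharacter is dominant for a minimal parabolic subgroup contained in
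$P$, so a conjugacy class contains at most one. Thus $\lambda_y=\lambda'$ is
independent of $y$, $j$ and $k$. It does exist, since by \eqref{E:nonzero}
the set $b_jC$ meets some $X_{\nu_j-2k\lambda}$. We have
$U_{\lambda'}\subset U$ and $\delta_P(\varpi^{\lambda'})=\kappa$.

Now take $C'=\bigcup_k\varpi^{k\lambda'}C$. We see that $\tau_k$ maps
$\varpi^{k\lambda'}b_jC\cap X_{\nu_j}$ onto $b_jC\cap X_{\nu_j-2k\lambda}$,
and that on this set it is translation by $\varpi^{-k\lambda'}$. Since
$\tau_k$ is $H$-equivariant, it follows that
$$
 (\tau_{k*}\beta_j)^M(\phi)=\beta_j^M(\varpi^{k\lambda'}\phi),
 \qquad\phi\in\mcS(b_jC).
$$
The right side of \eqref{E:nonzero} is therefore
$$
 \beta_j^M\Bigl(\mcR\Bigl(b_j\sum_k\varpi^{k\lambda'}f_k\Bigr)\Bigr).
$$
By \eqref{E:integral} for $\lambda'$, the inner sum is zero in $\mcS(X)_U$.
By exactness of the Jacquet functor it is zero in $\mcS(X_P^\circ)_U$. So the
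last expression vanishes, contrary to \eqref{E:nonzero}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{T:main}(3)}
Choose one $R$ for all the finitely many pairs consisting of a sector and an
index. A bounded distribution is a finite sum of distributions $\beta$, each
supported on a single $X_\nu$. If some $a_i\geq R$, then
Proposition~\ref{P:shift} gives
$$
 e_\grs\beta=-\sum_{k\geq1}\kappa^kz_k\,\tau_{k*}\beta.
$$
On the right, the sum of the coordinates of the Newton point has dropped by
at least $2$. By induction, the module $e_\grs\mcD_X^c$ of
Lemma~\ref{L:module} is generated by the $e_\grs\beta$ for which all
$a_i<R$. These span a finite-dimensional space by Lemma~\ref{L:finite}. \qed

\section{Proof of the theorem for spherical varieties}\label{sec:spherical}
In this section $\operatorname{char}F=0$ and $X$ is wavefront.

\subsection{Constructible functions}
A subset of $F^a\times\Z^r$ is \emph{definable} if it is first-order
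definable, with parameters, from the field $F$, the ordered group $\Z$ and
the valuation. The definable subsets of $\Z^r$ are the Presburger sets. Fix
an additive character $\psi$ of $F$ which is trivial on $\varpi\mathcal O$
but not on $\mathcal O$. A function on a definable set is
\emph{constructible} if it belongs to the $\C$-algebra generated by the
functions $a$, $q^a$ and $\psi\circ h$. Here $a$ and $h$ are definable maps
to $\Z$ and to $F$, respectively. We need the following results.
\begin{enumerate}
\item[(C1)] If $\varphi$ is constructible on $W\times F^m$, there is a
constructible function on $W$ which equals $\int\varphi(w,y)\,dy$ wherever
the integral converges absolutely \cite[Sections 3.1--3.2]{CGH}.
\item[(C2)] A definable subset of $F^a\times\Z^r$ is a finite union of sets
$$
 \{(w,n):w\in W,\ (v_F(p_1(w)),\ldots,v_F(p_m(w)),n)\in E\},
$$
where $W$ is semi-algebraic, the polynomials $p_i$ do not vanish on $W$, and
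$E$ is a Presburger set \cite[Section 6]{Denef}.
\item[(C3)] Countable semi-algebraic sets are finite, and the finite members
of a semi-algebraic family have bounded cardinality. Semi-algebraic
surjections have semi-algebraic sections \cite{Denef,vdD}.
\end{enumerate}
Statement (C1) extends to integrals over a semi-algebraic family of
submanifolds of a variety, against densities whose values on tangent frames
are of the form $q^a$ with $a$ definable. To see this, work in affine charts
and partition each submanifold according to the first coordinate projection
which is a local isomorphism at the given point. By (C3), each piece is a
finite disjoint union of definable graphs.

A set $\mcF$ of functions on a definable set $Y$ is \emph{uniformly
constructible} if there is one constructible function $\varphi$ on some
$F^a\times Y$ such that each member of $\mcF$ is a scalar multiple of some
$\varphi(w,\cdot)$. For functions on $X$ we apply this definition to their
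pullbacks to $G$.

\begin{lemma}\label{L:denef}
Let $\mcF$ be uniformly constructible on $\N^r$. There is a finite product
$$
 p(t)=\prod_l(1-c_lt^{m_l}),\qquad c_l\in q^\Z,\quad 0\ne m_l\in\N^r,
$$
such that $p(t)\sum_n\varphi(n)t^n$ is a polynomial for every
$\varphi\in\mcF$.
\end{lemma}
\begin{proof}
We may assume that the family is a single product
$\psi(h)\,q^{a_0}a_1\cdots a_k$. For a fixed parameter $w$, the image of
$h(w,\cdot)$ is countable, hence finite. So each member is a finite linear
combination of the functions $\one_{h(w,\cdot)=y}\,q^{a_0}a_1\cdots a_k$ with
$y\in F$. Apply (C2), with parameters $(w,y)$, to the graph of
$(a_0,\ldots,a_k)$ over the set $h=y$. Presburger functions are piecewise
affine. After changing the signs of some parameters, we are reduced to a
family $\varphi(\rho,\cdot)$, $\rho\in\N^m$, where
$$
 \varphi=\one_E\cdot(\text{a polynomial})\cdot q^{\text{an affine function}}
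$$
and $E\subset\N^m\times\N^r$ is a Presburger set. By \cite{ES}, the set $E$
is a finite disjoint union of translates of free submonoids. Hence
$\sum\varphi(\rho,n)u^\rho t^n$ is a polynomial divided by a product of
factors $1-c\,u^{\rho'}t^{n'}$ with $(\rho',n')\ne0$. Take the coefficient of
$u^\rho$. The factors with $\rho'\ne0$ contribute only finitely many terms to
it. So we can take for $p$ the product of the factors with $\rho'=0$.
\end{proof}

Fix a sector and a set of indices $I$, and put
$T_0=(1+\varpi^k\mathcal O)^I$ with $k\geq1$; this group acts on $X$ through
the $\lambda_i$. The set of pairs $(t,n)$ with $t\in\varpi^{-n}T_0$ is
definable, because $\varpi^\Z(1+\varpi^k\mathcal O)$ has finite index in
$F^\times$. Let $\mcF$ be a uniformly constructible set of $T_0$-fixed
functions on $X$. Integrating over $\varpi^{-n}T_0$, we see that the
functions $n\mapsto\varphi(\varpi^{-n}x)$, $\varphi\in\mcF$, are uniformly
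constructible on $\N^I$.

\subsection{The statement}
\begin{theorem}\label{T:constructible}
Let $K\subset G$ be a compact open subgroup, let $\mcF\subset C^\infty(X)^K$
be uniformly constructible, and let $V\subset C^\infty(X)$ be the
subrepresentation generated by $\mcF$.
\begin{enumerate}
\item There is a generic $z\in\mcZ_G$ such that $zV\subset\mcS(X)$.
\item The representation $V$ is finitely generated.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{L:proper}
For every face, the lattice $\varpi^{\Z^I}$ acts properly on $M/M_x$. For
every sector, the map $\N^r\to X$, $n\mapsto\varpi^{-n}x$, is proper.
\end{lemma}
\begin{proof}
Suppose that $t\in\Gm^I$ maps into the algebraic group $M_x$. Then
$t\bar u\in G_x$ for some $\bar u\in\bar U$. By (b) we have $\bar u=1$, so by
(c) there are finitely many such $t$. The product of a central torus and
$M_x$ is a closed subgroup. Hence the orbit maps of $\Gm^I$ in $M/M_x$ are
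finite, and the first assertion follows.

If the second assertion failed, then $b_j^{-1}x$ would stay in a compact set
for some face and some $b_j\to\infty$. If $P=G$, this contradicts the first
assertion. If $P\ne G$, the set $bKb^{-1}x$ contains an orbit of
$b(K\cap\bar U)b^{-1}$ over each point of a fixed open subset of $M/M_x$. So
$\vol(Kb_j^{-1}x)\to\infty$, which is again a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T:constructible}(1)}
Fix a face. Choose $T_0$ so small that its image lies in
$\gamma^{-1}K\gamma$ for all $\gamma\in\Gamma$. The space $V^{T_0}$ is
spanned by the averages $e_{T_0}g\varphi$, with $g\in G$ and
$\varphi\in\mcF$. By (C1) they are uniformly constructible. Apply
Lemma~\ref{L:denef} to their restrictions to $\N^I$, and put
$$
 D=\prod_l(\varpi^{m_l}-c_l)\in\mcZ_M.
$$
For $\varphi\in V^{T_0}$, the number $(D\varphi)(\varpi^{-n}x)$ is the
coefficient of $t^{n+\sum m_l}$ in the polynomial
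$p(t)\sum_{n'}\varphi(\varpi^{-n'}x)t^{n'}$. Therefore
\begin{equation}\label{E:D}
 (D\varphi)(b^{-1}x)=0\qquad\text{for deep }b.
\end{equation}

By Lemma~\ref{L:proper}, the element $\varpi^{m_l}$ preserves no nonempty
compact subset of $M/M_x$. So $D$ is injective on $\mcS(M/M_x)$. It is thus a
non-zero-divisor modulo the annihilator of this module, and it does not
vanish identically on any component of $\Sigma_P$. By Lemma~\ref{L:thin}, a
generic element of $\mcZ_G$ kills $V_{H_P}/DV_{H_P}$. Let $z$ be the product
of these elements over all faces.

Suppose that $z\varphi\notin\mcS(X)$ for some $\varphi\in\mcF$. By
Lemma~\ref{L:limit}(1) there are a face, an element
$g\in\Gamma\varpi^{-\N^r}$ and a sequence $b_j\to\infty$ such that
$(zg^{-1}\varphi)(b_j^{-1}x)\ne0$. Write
$zg^{-1}\varphi=D\varphi'+\varphi''$, where $\varphi''$ has image zero in
$V_{H_P}$. The group $T_0$ fixes $g^{-1}\varphi$ and normalizes $H_P$. After
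averaging over it, we may assume that $\varphi'\in V^{T_0}$. By \eqref{E:D}
and Lemma~\ref{L:limit}(2), both terms vanish at $b_j^{-1}x$ for large $j$.
This is a contradiction. \qed

\subsection{Proof of Theorem~\ref{T:constructible}(2)}
As in Lemma~\ref{L:fg}, choose finitely many sectors, with points $x_a$, such
that the sets $K\varpi^{-n}x_a$ cover $X$. Equality of two of these orbits is
a definable condition on the exponents. Let $E_a$ be the set of those $n$ for
which $(a,n)$ is the lexicographically first label of its orbit; it is
definable. For each sector choose $K'\subset K$ as in Lemma~\ref{L:fg}, with
an Iwahori factorization for $P_0$, so that the Hecke operators
$S_n=e_{K'}\varpi^{-n}e_{K'}$ satisfy $S_nS_{n'}=S_{n+n'}$.

For a formal power series $c(t)=\sum c(n)t^n$, put
$c(S)f_{x_a}=\sum c(n)S_nf_{x_a}$. The $n$th term is supported in
$K\varpi^{-n}x_a$, so the sum is locally finite by Lemma~\ref{L:proper}. By
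\eqref{E:generators}, every $\varphi\in\mcF$ can be written as
$$
 \varphi=\sum_ae_K\,c_{a,\varphi}(S)f_{x_a},\qquad
 c_{a,\varphi}(n)=\one_{E_a}(n)\vol(K\varpi^{-n}x_a)\,\varphi(\varpi^{-n}x_a).
$$
The function $y\mapsto\vol(Ky)$ is constructible by (C1). Hence the
$c_{a,\varphi}$ are uniformly constructible, and Lemma~\ref{L:denef} gives
$c_{a,\varphi}=h_{a,\varphi}/p_a$, where $h_{a,\varphi}$ is a polynomial and
$p_a$ is independent of $\varphi$. Put $\Phi_a=p_a^{-1}(S)f_{x_a}$. Then
$$
 \varphi=\sum_ae_K\,h_{a,\varphi}(S)\,\Phi_a.
$$
Thus $V$ lies in the subrepresentation of $C^\infty(X)$ generated by the
finitely many functions $\Phi_a$. It is finitely generated by (B1). \qed

\subsection{Proof of Theorem~\ref{T:spherical}}
For $y\in X$, choose definably a basis of a complement to
$\mathfrak h\cap\grg_y$ in $\mathfrak h$. If $Hy$ carries an invariant
measure, normalize it by giving volume $1$ to the corresponding tangent frame
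at $y$. Its value on any tangent frame of $Hy$ is then $q^a$, where $a$ is a
definable function of $y$ and of the frame. By (C1), for each $f\in\mcS(X)$
the functions $T_\alpha f$, with $\alpha$ an orbital measure, are uniformly
constructible.

Let $f_1,\ldots,f_m$ generate $e_\grs\mcS(X)$, and let $K$ fix them. Apply
Theorem~\ref{T:constructible} to the set of all $T_\alpha f_i$. Its first
part gives a generic $z^\grs$ with $z^\grs e_\grs\alpha\in\mcZ_X$ for all
orbital measures. The element with components $e_\grs z^\grs$ proves (1). The
map $\alpha\mapsto(T_\alpha f_i)_i$ embeds the module in (2) into $(V^K)^m$,
which is finite over $Z_\grs$ by the second part and (B1). \qed

\begin{remark}
The same proof applies to any uniformly constructible set of locally
integrable $H$-invariant functions, with no condition on supports. For
example, let $p$ be a conjugation-invariant regular function on a reductive
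group over $F$. Then $\psi\circ p$ lies in the rational Bernstein center of
\cite{BK}.
\end{remark}

\section{Quadrics and the triple product}\label{sec:examples}
\subsection{Proof of Theorem~\ref{T:examples}(1)}
Here $\theta_x$ is conjugation by the reflection $r_x$ in the vector $x$. Let
$\lambda\ne0$ satisfy $\theta\lambda=-\lambda$. Then $r_{x_0}$ exchanges the
positive and negative weight spaces of $\lambda$ in $V$. Since $r_{x_0}-1$
has rank one, these spaces are lines. So a proper $\theta$-split $P$ is the
stabilizer of an isotropic line $Fe$. From $(e,r_xe)=-2(e,x)^2$ we get
$$
 X_P^\circ=\{x\in X:(e,x)\ne0\}.
$$
Let $V_0$ be the orthogonal complement of $e$ and $x_0$. Then
$M=F^\times\times\SO(V_0)$, where $a\in F^\times$ multiplies $e$ by $a$. We
have $M\cap H=\SO(V_0)$ and $\delta_P(a)=|a|^{n-2}$. Moreover,
$$
 X\smallsetminus X_P^\circ=\{w+te:w\in V_0,\ (w,w)=1,\ t\in F\}.
$$
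The orbits of $U$ on this set are the lines $w+Fe$. So the map to the
$U$-coinvariants is integration in $t$, and $M$ acts on $Q_P$ by the
character $|a|$. After normalization this becomes $|a|^{2-n/2}$. Hence the
maximal ideal of $\omega_n$ is contained in $\mcI_X$, and therefore in
$\mcJ_X$.

It remains to see that $1\notin\mcJ_X$. As $x_0^\perp$ is isotropic, the
closed $H$-orbit $X\cap x_0^\perp$ is nonempty and noncompact. Let $\alpha$
be its invariant measure. Then $(T_\alpha f)(y)$ is the integral of $f$ over
$X\cap y^\perp$. If $f\geq0$ and $f(x_0)>0$, it is positive for all
$y\in X\cap x_0^\perp$. Thus $\alpha\notin\mcZ_X$. \qed

\begin{remark}
For the determinant form on $2\times2$ matrices one has
$X=\mathrm{SL}(2,F)$, and we recover the factor $t-2$ of
\cite[Section 7]{BK}. For $n=3$, the space $X$ consists of pairs of distinct
points of $\mathbb P^1(F)$, and $\omega_3$ is the cuspidal support of the
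Steinberg representation. This representation embeds in $\mcS(X)$ by
$\phi\mapsto\phi(y_1)-\phi(y_2)$, and every common denominator kills it. So,
in contrast with the group case, one cannot require a common denominator to
act injectively on $\mcS(X)$.
\end{remark}

\subsection{Proof of Theorem~\ref{T:examples}(2)}
Put $G_1=\PGL(2)$ and $K=G_1(\mathcal O)$, and give $K$ volume $1$. Let $o$
be the vertex of the tree fixed by $K$. Identify $X$ with $G_1\times G_1$,
with the action
$$
 (g_1,g_2,g_3)(y_2,y_3)=(g_2y_2g_1^{-1},g_3y_3g_1^{-1}).
$$
Let $\mathcal O[\xi]$ be the ring of integers of the unramified quadratic
extension, embedded in $M_2(\mathcal O)$. For $k\geq0$ let $\gamma_k\in K$ be
the image of $1+\varpi^k\xi$. Its fixed vertices form the ball of radius $k$
about $o$. Define
$$
 \alpha(f)=\sum_{k\geq1}\frac1{k!}
   \int_{G_1}f(g^{-1}\gamma_0g,\,g^{-1}\gamma_kg)\,dg.
$$
The map $g\mapsto g^{-1}\gamma_0g$ is proper. So $\alpha$ is an invariant
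Radon measure, supported on the closed set $H(\{\gamma_0\}\times K)$.

Let $\Theta$ be the character of an irreducible cuspidal representation of
$\PGL(2,\mathbb F_q)$, inflated to $K$ and extended by zero. Let $t_n$ be the
characteristic function of $\{g:d(o,go)=n\}$, with edges of length $1$, and
put $f_n(y_2,y_3)=t_n(y_2)\Theta(y_3)$. Then $f_n$ is the image of $f_0$
under the Hecke operator $t_n$ of the second factor of $G$. The function
$f_0$ is fixed by the second copy of $K$, and under the first and third
copies it is isotypic of cuspidal type. Hence $0\ne f_0\in e_\grs\mcS(X)$,
where $\grs$ is cuspidal in the first and third factors and is the unramified
principal series component in the second. The ring $Z_\grs$ acts on $f_0$
through its isomorphism with the spherical Hecke algebra $\C[t_1]$.

A vertex at distance $i\geq1$ from $o$ is moved by $\gamma_0$ a distance
$2i$. At this vertex $\gamma_k$ has trivial reduction if $k>i$, and
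nontrivial unipotent reduction if $k=i$; if $k<i$, it does not fix the
vertex. The corresponding values of $\Theta$ are $q-1$, $-1$ and $0$. So
$a_n=\alpha(f_n)$ vanishes for odd $n$, and
$$
 a_{2i}=(q+1)q^{i-1}\Bigl((q-1)\sum_{k>i}\frac1{k!}-\frac1{i!}\Bigr)
 \sim-\frac{(q+1)q^{i-1}}{i!}.
$$

Suppose that $z\alpha\in\mcZ_X$, and write $e_\grs z=p(t_1)$. Since
$T_\alpha(zf_0)$ has compact support, $\alpha(t_np(t_1)f_0)=0$ for large $n$.
We have $t_nt_1=t_{n+1}+qt_{n-1}$ for $n\geq2$. If $p\ne0$, the sequence
$a_n$ therefore satisfies, for large $n$, a nontrivial linear recurrence with
constant coefficients. Running such a recurrence backward shows that a
solution which decays faster than every exponential is eventually zero. Ours
is not, so $p=0$. Thus $z$ vanishes on $\Spec Z_\grs$, which meets
$\Sigma_X$, and $z$ is not generic. \qed

\begin{thebibliography}{99}
\bibitem{BM}
D. Barbasch and A. Moy, \emph{A new proof of the Howe conjecture}, Journal of
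the American Mathematical Society \textbf{13} (2000), 639--650.

\bibitem{BO}
Y. Benoist and H. Oh, \emph{Polar decomposition for $p$-adic symmetric
spaces}, International Mathematics Research Notices (2007);
arXiv:math/0612305.

\bibitem{BD}
J. Bernstein, \emph{Le ``centre'' de Bernstein}, edited by P. Deligne, in
Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984,
1--32.

\bibitem{BlD}
P. Blanc and P. Delorme, \emph{Vecteurs distributions $H$-invariants de
repr\'esentations induites, pour un espace sym\'etrique r\'eductif
$p$-adique $G/H$}, Annales de l'Institut Fourier \textbf{58} (2008),
213--261.

\bibitem{BK}
A. Braverman and D. Kazhdan, \emph{Invariant distributions and common
denominators in the Bernstein center}, arXiv:2611.22801.

\bibitem{CC}
P.-H. Chaudouard and C. Chen, \emph{Generic distinction of induced
representations: the case of symmetric spaces}, arXiv:2610.27458.

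\bibitem{CM}
F. Chen and N. Matringe, \emph{The algebraic theory of non-archimedean
intertwining periods}, arXiv:2610.17783.

\bibitem{Clozel}
L. Clozel, \emph{Orbital integrals on $p$-adic groups: a proof of the Howe
conjecture}, Annals of Mathematics \textbf{129} (1989), 237--251.

\bibitem{CGH}
R. Cluckers, J. Gordon, and I. Halupczok, \emph{Integrability of oscillatory
functions on local fields: transfer principles}, Duke Mathematical Journal
\textbf{163} (2014), 1549--1600; arXiv:1111.4405.

\bibitem{Deligne}
P. Deligne, \emph{Le support du caract\`ere d'une repr\'esentation
supercuspidale}, Comptes Rendus de l'Acad\'emie des Sciences, S\'erie A
\textbf{283} (1976), 155--157.

\bibitem{DHS}
P. Delorme, P. Harinck, and Y. Sakellaridis, \emph{Paley--Wiener theorems for
a $p$-adic spherical variety}, Memoirs of the American Mathematical Society
\textbf{269} (2021); arXiv:1410.2279.

\bibitem{Denef}
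J. Denef, \emph{The rationality of the Poincar\'e series associated to the
$p$-adic points on a variety}, Inventiones Mathematicae \textbf{77} (1984),
1--23.

\bibitem{vdD}
L. van den Dries, \emph{Algebraic theories with definable Skolem functions},
Journal of Symbolic Logic \textbf{49} (1984), 625--629.

\bibitem{ES}
S. Eilenberg and M.-P. Sch\"utzenberger, \emph{Rational sets in commutative
monoids}, Journal of Algebra \textbf{13} (1969), 173--191.

\bibitem{He}
X. He, \emph{Cocenters of $p$-adic groups, I: Newton decomposition}, Forum of
Mathematics, Pi \textbf{6} (2018), e2.

\bibitem{HW}
A. G. Helminck and S. P. Wang, \emph{On rationality properties of involutions
of reductive groups}, Advances in Mathematics \textbf{99} (1993), 26--96.

\bibitem{KT}
S. Kato and K. Takano, \emph{Subrepresentation theorem for $p$-adic symmetric
spaces}, International Mathematics Research Notices (2008).

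\bibitem{KK}
F. Knop and B. Kr\"otz, \emph{Reductive group actions}, arXiv:1604.01005.

\bibitem{Lagier}
N. Lagier, \emph{Terme constant de fonctions sur un espace sym\'etrique
r\'eductif $p$-adique}, Journal of Functional Analysis \textbf{254} (2008),
1088--1145.

\bibitem{MT}
A. Moy and M. Tadi\'c, \emph{A construction of elements in the Bernstein
center for quasi-split groups}, American Journal of Mathematics \textbf{130}
(2008), 185--229.

\bibitem{Offen}
O. Offen, \emph{On parabolic induction associated with a $p$-adic symmetric
space}, Journal of Number Theory \textbf{170} (2017), 211--227.

\bibitem{RR}
C. Rader and S. Rallis, \emph{Spherical characters on $p$-adic symmetric
spaces}, American Journal of Mathematics \textbf{118} (1996), 91--178.

\bibitem{Renard}
D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques},
Cours Sp\'ecialis\'es \textbf{17}, Soci\'et\'e Math\'ematique de France,
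2010; English version arXiv:2607.08308.

\bibitem{SV}
Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on
spherical varieties}, Ast\'erisque \textbf{396} (2017); arXiv:1203.0039.
\end{thebibliography}
\end{document}
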